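\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{\pm1\}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\stab}{\mathsf{Stab}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\mc}{\mathcal}

\title{An Approximation Dichotomy for Satisfiable Even Boolean CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Boolean predicate is even if it is invariant under negating all of its inputs. Assuming the Rich $2$-to-$1$ Games Conjecture, we prove the Approximation Dichotomy Conjecture of Bhangale, Khot and Minzer for all even Boolean predicates, of every arity. A single polynomial-time algorithm, combining semidefinite programming with linear equations over $\Z$, distinguishes satisfiable instances from instances of value below a threshold $s_*$, and the same task with $s_*+\eps$ is NP-hard. We also obtain, under the same assumption, a dichotomy for all promise CSPs whose strict relations are Boolean and even.

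The main step is an unconditional invariance principle for $k$-wise correlations, which allows arbitrary $k$ and arbitrary Abelian embeddings. Its proof uses no inverse theorem for these correlations. Instead, we attach a measure-preserving system to each variable, and solve the instance along the tower of Host--Kra factors with the help of a Ramsey theorem for equipartitions.
\end{abstract}

\section{Introduction}

How well can one approximate a constraint satisfaction problem (CSP) that is promised to be satisfiable? For \emph{almost} satisfiable instances, Raghavendra~\cite{Rag} showed that the Unique Games Conjecture makes a basic semidefinite program (SDP) optimal. This fails for satisfiable instances, where Gaussian elimination can do better. The Approximation Dichotomy Conjecture~\cite{BKM1,BKM5} asserts that there is nevertheless a sharp threshold between polynomial time and NP-hardness.

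The series of works that includes~\cite{BKM1,BKM5,BKLM6,BKLM7} approaches this conjecture through the correlations
\begin{equation}\label{eq:corr}
\E_{(x_1,\dots,x_k)\sim\mu^{\otimes n}}[f_1(x_1)\cdots f_k(x_k)]
\end{equation}
that govern dictatorship tests. Bhangale, Khot, Liu and Minzer~\cite{BKLM6} proved an inverse theorem for~\eqref{eq:corr} when $k=3$ and $\mu$ is pairwise-connected: the functions correlate with a low-degree function times a product function. In~\cite{BKLM7} they treat all $k$ when $\mu$ has no Abelian embedding. On the algorithmic side,~\cite{BKM5} gives a hybrid algorithm and a matching dictatorship test for ``mildly symmetric'' predicates of arity $3$, a class that excludes embeddings into $\Z$.

\paragraph{The issue of large arity:} for general $k$, the correlations~\eqref{eq:corr} include the Gowers norms of all orders, already for even distributions on $\bits^k$. Polynomial phases and nilsequences then become strategies in the dictatorship test. An optimal algorithm has to compete with all of them, although it only has vectors and integer solutions to work with.

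\subsection{Main Results}
\subsubsection{The Approximation Dichotomy}

We allow the objective function to differ from the promise.

\begin{definition}
An \emph{even template} consists of a finite set $B$ and finitely many pairs $(R,\phi)$, where $R=-R\subseteq\bits^k$ and $\phi\colon B^k\to[0,1]$, such that some map $\bits\to B$ sends every $R$ into $\phi^{-1}(1)$. An instance $\Upsilon$ has variables $V$ and positively weighted constraints $C$, each applying a pair $(R_C,\phi_C)$ to a tuple of variables. It is \emph{satisfiable} if some $x\in\bits^V$ satisfies every $R_C$. Its value $\val(\Upsilon)$ is the maximum over $B^V$ of the weighted average of the $\phi_C$.
\end{definition}

Ordinary Max-CSPs have $B=\bits$ and $\phi=1_R$. Examples are Not-All-Equal, $k$-in-$2k$, parities of even length, and every other even predicate, with or without negated literals.

A \emph{rich $2$-to-$1$ game} is a weighted bipartite graph with a $2$-to-$1$ map $\pi_{uv}\colon[2n]\to[n]$ on each edge, such that for every left vertex $u$, a random edge at $u$ induces a uniformly random pairing of $[2n]$. Its value is the largest fraction of edges on which a labeling $\ell$ can satisfy $\pi_{uv}(\ell(u))=\ell(v)$.

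\begin{conjecture}[Rich $2$-to-$1$ Games Conjecture with perfect completeness~\cite{Rich}]\label{conj}
For every $\delta>0$ there is $n$ such that it is NP-hard to distinguish rich $2$-to-$1$ games of value $1$ from those of value at most $\delta$.
\end{conjecture}

\begin{theorem}\label{thm:main}
For every even template there is a polynomial-time algorithm that accepts all satisfiable instances and has the following property. Let $s_*$ be the infimum of the values of the instances it accepts. Then, assuming Conjecture~\ref{conj}, for every $\eps>0$ it is NP-hard to distinguish satisfiable instances from instances of value at most $s_*+\eps$.
\end{theorem}

By definition, the algorithm distinguishes satisfiable instances from those of value less than $s_*$. Thus $s_*$ is the exact threshold.

\subsubsection{The Invariance Principle}

The algorithm searches for the following object. We assume throughout that every variable occurs in some constraint.

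\begin{definition}\label{def:cert}
A \emph{certificate} for $\Upsilon$ assigns to each constraint $C$ a rational, negation-invariant distribution $\mu_C$ on the assignments to its variables that satisfy $R_C$, such that:
\begin{enumerate}
\item There is a rational positive semidefinite matrix $K$ with $K_{uv}=\E_{x\sim\mu_C}[x_ux_v]$ for all $C$ and $u,v\in C$.
\item Every $t$ in the support of any $\mu_C$ extends to a vector in $\Z^V$ whose restriction to each constraint $C'$ is an integer affine combination of the support of $\mu_{C'}$.
\end{enumerate}
\end{definition}

We also need a notion of an influential coordinate. A \emph{type} $\tau=(q_1,\dots,q_r)$ is a list of positive rationals with sum $1$, which we call the weights of the \emph{letters} $1,\dots,r$. Let $\bar q(\pm j)=q_j/2$ be the induced measure on the \emph{signed letters} $\pm[r]$. We view $x\in\bits^r$ as an odd function on $\pm[r]$. For a function $F$ on $\bits^n$ and a \emph{signed map} $\alpha\colon[n]\to\pm[r]$, the minor $F^\alpha$ is the function $F^\alpha(x)=F(x\circ\alpha)$ on $\bits^r$.

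\begin{definition}
A \emph{statistic} is a continuous real function $g$ of the table $F^\alpha$. Let $\chi\colon\pm[r]\to[-1,1]$ have mean zero. The \emph{effect} of coordinate $i$ with respect to $(\tau,g,\chi)$ is
\[
D_i(g)=\E_{\alpha\sim\bar q^{\,n}}[g(F^\alpha)\chi(\alpha_i)].
\]
\end{definition}

By Bessel's inequality, $\sum_iD_i(g)^2\le\|g\|_\infty^2$. Unlike low-degree influences, effects detect a coordinate that merely selects which of two long parities $F$ computes.

\begin{theorem}\label{thm:inv}
Let $\Upsilon$ have a certificate, and let $\eps>0$. There are $\delta>0$ and finitely many triples $(\tau,g,\chi)$ such that the following holds for all $n$ and all $F\colon\bits^n\to B$ whose effects with respect to these triples are at most $\delta$ in absolute value. There is a distribution on $B^V$ whose marginal on each constraint $C$ is $\eps$-close in total variation to the law of $(F(x_v))_{v\in C}$ for $(x_v)_{v\in C}\sim\mu_C^{\otimes n}$.
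\end{theorem}

\begin{remark}
Theorem~\ref{thm:inv} is unconditional. It says that every integrality gap of the algorithm gives a dictatorship test with perfect completeness and matching soundness. Its proof is by compactness and gives no bound on $\delta$. Accordingly, Theorem~\ref{thm:main} concerns the decision problem, as does the conjecture in~\cite{BKM5}.
\end{remark}

\subsection{An Application to Promise CSPs}

\begin{theorem}\label{thm:pcsp}
Assume Conjecture~\ref{conj}. Let $(\mathbb A,\mathbb B)$ be a finite promise template in which $\mathbb A$ has domain $\bits$ and relations closed under negation. Then the decision problem $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is solvable in polynomial time or is NP-hard.
\end{theorem}

Earlier Boolean dichotomies assume, for instance, that the relations are invariant under permuting coordinates~\cite{FKOS}, or that the polymorphisms are monotone~\cite{BGS}. The latter result also uses Conjecture~\ref{conj}; see~\cite{BM} for more recent work.

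\subsection{Related and Future Works}

\paragraph{Related works:} our algorithm is a variant of the hybrid algorithm of~\cite{BKM5}, and is related to the combined and singleton relaxations of~\cite{BGWZ,Zhuk}. Chan and Ng have also combined the SDP with singleton integer equations, as reported in~\cite{NVZ}. What is new here is the analysis. Conjecture~\ref{conj} was used to convert dictatorship tests into hardness results in~\cite{Slice}. Proofs of the Unique Games Conjecture and of the $2$-to-$1$ Conjecture with perfect completeness were announced recently~\cite{OAI}, but to our knowledge the rich version with perfect completeness is open.

Our main external tools are the structure theorems of Candela and Szegedy~\cite{CS}, Kallenberg's representation of rotatable functionals~\cite{Kal}, and the partite lemma of Hubi\v cka, Kone\v cn\'y, Soki\'c and Todor\v cevi\'c~\cite{HKST}. We state each where it is used.

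\paragraph{Future works:} we do not settle the case of Boolean predicates that are not even. The main obstacle is Section~\ref{sec:shift}, where evenness lets us negate a small set of coordinates without leaving the support of the test.

\subsection{Preliminaries}

Let $\Gamma=\Z^{\oplus\mathbb N}$. Its \emph{Boolean part} is the set of its $0/1$ vectors, and a \emph{frame} is a finite tuple that extends to a basis. Put $e_{-j}=-e_j\in\Z^r$. The differences $e_a-e_b$, for $a,b\in\pm[r]$, generate the lattice $\mathsf L_r$ of integer vectors with even sum. The group $\Delta_r=\mathsf L_r\otimes\Gamma$ acts on arrays $J=(J_x(z))_{x\in\bits^r,z\in\Gamma}$ by the \emph{shifts}
\[
(T_{\theta\otimes h}J)_x(z)=J_x\big(z+\tfrac{\theta\cdot x}{2}h\big).
\]
We write $L^2_0(\tau)$ for the space of mean-zero functions on $(\pm[r],\bar q)$. A signed map $\alpha$ \emph{carries} a type $\tau'$ to $\tau$ if the letters it sends to $\pm j$ have total weight $q_j$ for each $j$. In that case we extend $\alpha$ oddly, and $f\mapsto f\circ\alpha$ is an isometry $L^2_0(\tau)\to L^2_0(\tau')$. All compact spaces are metrizable.

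\section{Proof Overview}

Most of the paper proves Theorem~\ref{thm:inv}. We take functions whose effects tend to zero, and pass to the limit of the laws of their random minors.

\subsection{Creating a Group Action}
An integer solution cannot be substituted into a function on $\bits^n$. To make room for it, we add letters of vanishingly small weight. Flipping them produces a cubic exchangeable array, which extends canonically from the Boolean part to all of $\Gamma$. The resulting arrays are invariant in law under the shifts, and every shift-invariant quantity is noise stable. Since no coordinate has a noticeable effect, these quantities are functions of Gaussians, which the SDP vectors let us sample consistently.

\subsection{Climbing the Host--Kra Tower}
Once the Gaussians are fixed, each variable is an ergodic system and each constraint is an ergodic joining. It suffices to find a global solution in the $k$-th Host--Kra factors, and we do so by induction on $k$, for all instances at once.

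Suppose that each variable $v$ has two points $z_v^-,z_v^+$ that differ only by an element $a_v$ of the top structure group, and that $(z_v^{t_v})_v$ satisfies the constraint $C$ for every $t$ in the support of $\mu_C$. Then any integer solution $(n_v)$ gives the global solution $z_v^-+\frac{n_v+1}{2}a_v$. To find such pairs, we apply the induction hypothesis to a much larger auxiliary instance. A Euclidean Ramsey lemma then gives one minor that is nearly constant on prescribed slices at level $k-1$. A second Ramsey argument inside this minor produces $z_v^\pm$.

\section{Nilspaces and Their Lattice Extensions}\label{sec:nil}

Our nilspaces $X$ are compact and ergodic, and are inverse limits of their $k$-step factors $X_k$. We use the following standard facts~\cite{ACS,Can}; for lifting from $\Z^n$ see~\cite[Appendix A]{CGS}.
\begin{itemize}
\item[(N1)] $X_0$ is a point, and $X_k$ is a principal bundle over $X_{k-1}$ with a compact Abelian structure group $A_k$. Every morphism from $\{0,1\}^n$ or $\Z^n$ to $X_{k-1}$ lifts to $X_k$, and the lifts form a torsor under the $A_k$-valued polynomials of degree at most $k$. Continuous morphisms induce continuous homomorphisms of the structure groups.
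\item[(N2)] In a $(k+1)$-cube of $X_k$, each vertex is a continuous function of the others. The seminorm $U^{k+1}$ is a norm on $L^\infty(X_k)$.
\item[(N3)] For bounded Borel functions $f_\omega$, the Haar average of $\prod_{\omega\ne0}f_\omega(c(\omega))$ over the $n$-cubes $c$ with $c(0)=x$ is continuous in $x$.
\end{itemize}
By (N1), $\Hom(\Gamma,X)$ has a unique \emph{Haar measure} whose image at each level $k$ is invariant under adding polynomials of degree at most $k$. It is invariant under affine automorphisms of $\Gamma$. It restricts to the Haar measures on cubes, which have full support. Moreover, if vectors $c^j$ and tuples $h^j$ together form a frame, then the restrictions to the sets $c^j+\mathrm{span}(h^j)$ are independent, because polynomials can be prescribed on these sets independently.

\subsection{Cubic Exchangeable Arrays}

A random array on the Boolean part of $\Gamma$ is \emph{cubic exchangeable} if, for each $d$, its restrictions along all injective cube morphisms from $\{0,1\}^d$ have the same law. Each coordinate of such a morphism is $0$, $1$, $\omega_i$ or $1-\omega_i$. Given a Borel map $m$ from $X$ to the probability measures on a compact space $\Omega$, sample a Haar morphism $\varphi\colon\Gamma\to X$, and then sample $G(z)\sim m(\varphi(z))$ independently for all $z$. Call the law of $G$ on the Boolean part $\sigma_{X,m}$.

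\begin{fact}[Candela--Szegedy~\cite{CS}]\label{fact:exch}
Every cubic exchangeable law is a mixture of laws $\sigma_{X,m}$, and these are extreme points of the set of cubic exchangeable laws.
\end{fact}

\begin{lemma}\label{lem:rigid}
Suppose that $\sigma_{Y,m}$ is $X$-valued and is the Haar measure on the cubes of $X$. Then there is a continuous morphism $p\colon Y\to X$ such that $m(y)$ is the point mass at $p(y)$ for almost every $y$. Moreover, $p$ sends the Haar measure of $\Hom(\Gamma,Y)$ to that of $\Hom(\Gamma,X)$.
\end{lemma}
\begin{proof}
The $X_k$-value at a vertex is determined by the other values, by (N2). It is also independent of them given the morphism into $Y$. So $m(y)$ is almost always a point mass, say at $p(y)$.

Let $f\in C(X_k)$. On $(k+1)$-cubes, $f(c(0))$ is a uniform limit of sums of products of functions of the other vertices. By (N3), $f\circ p$ is almost everywhere equal to a continuous function. Hence $p$ may be taken continuous, and it is a morphism since Haar measures have full support.

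For the last claim it suffices that each map $A_k(Y)\to A_k(X)$ be onto. Otherwise a nontrivial character $\psi$ vanishes on its image. Take a nonzero $f\in C(X_k)$ with $f(x+a)=\psi(a)f(x)$. Then $\|f\circ p\|_{U^k}=\|f\|_{U^k}=0$ by (N1), while $f\circ p$ is a nonzero function on $Y_{k-1}$. This contradicts (N2).
\end{proof}

\begin{lemma}\label{lem:ext}
The law of $G$ on all of $\Gamma$ depends only on $\sigma_{X,m}$.
\end{lemma}
\begin{proof}
Suppose $\sigma_{X,m}=\sigma_{X',m'}$. Cubic exchangeable laws correspond to laws of arrays indexed by the countable atomless Boolean ring without unit that are invariant under its automorphisms and translations. Indeed, this group is transitive on the cubes of each dimension with disjoint nonzero directions. In this model, the relatively independent joining of $(\varphi,G)$ and $(\varphi',G)$ over $G$ is invariant. So we get a cubic exchangeable triple $(\varphi,G,\varphi')$.

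By Fact~\ref{fact:exch} we may pass to a component, modeled on a nilspace $Y$, which has the same two marginals. Lemma~\ref{lem:rigid} gives $p\colon Y\to X$ and $p'\colon Y\to X'$. Let $m''(y)$ be the conditional law of the $G$-value in this model. For $f\in C(\Omega)$, the variables $f(G(z))-\int f\,dm(\varphi(z))$ are independent and centered given $\varphi$. So all uniformity seminorms of $y\mapsto\int f\,d(m''(y)-m(p(y)))$ vanish, and $m''=m\circ p$ almost everywhere. Likewise $m''=m'\circ p'$. Now use the last claim of Lemma~\ref{lem:rigid}.
\end{proof}

Denote this law by $\Ext(\sigma_{X,m})$. The map $\Ext$ has an analytic graph, as nilspaces can be coded by closed subsets of powers of the Hilbert cube, and so it is Borel. We extend it to mixtures by integration. By Lemma~\ref{lem:ext} it commutes with independent products, and with applying a fixed map or Markov kernel independently at every site.

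\begin{lemma}\label{lem:twopoint}
Let $G$ be an array on $\Gamma\oplus\Z c$ whose law is in the image of $\Ext$, and let $s=\pm1$. Then the law of $(G(z),G(c+sz))_{z\in\Gamma}$ is the image under $\Ext$ of its Boolean part.
\end{lemma}
\begin{proof}
The Boolean part is cubic exchangeable by affine invariance. It suffices to treat a Haar morphism $G=\varphi$. Consider two properties of a random pair of morphisms $(\varphi_+,\varphi_-)$.
\begin{enumerate}
\item[(a)] For every cube $\kappa$ of $\Gamma$, the maps $\varphi_+\circ\kappa$ and $\varphi_-\circ\kappa'$ are opposite faces of a cube. Here $\kappa'=\kappa$ if $s=1$, and $\kappa'(\omega)=\kappa(\mathbf 1-\omega)$ if $s=-1$.
\item[(b)] The law at level $k$ is invariant under the group $\mc P_k$ of pairs $(P,s^kP+Q)$ of $A_k$-valued polynomials with $\deg P\le k$ and $\deg Q\le k-1$.
\end{enumerate}
Two pairs that satisfy (a) and agree at level $k-1$ differ at level $k$ by an element of $\mc P_k$. So at most one law has both properties. The pair $(\varphi(z),\varphi(c+sz))$ clearly has (a). It has (b) because, for $(P_+,P_-)\in\mc P_k$, the polynomial $z+jc\mapsto P_+(z)+j(P_-(sz)-P_+(z))$ has degree at most $k$.

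Now consider the extension of the Boolean part. By Lemma~\ref{lem:rigid}, almost every component is given by two continuous morphisms $Y\to X$. The closed condition in (a) holds on almost every cube of $Y$, hence on all of them, so (a) holds. Finally, adding an independent Haar element of $\mc P_k$ preserves the Boolean law at level $k$, and the Haar measure of $\mc P_k$ is the extension of its own Boolean part. Since $\Ext$ commutes with this addition, (b) holds too.
\end{proof}

\subsection{Host--Kra Factors}

\begin{fact}[\cite{HK,CS}]\label{fact:hk}
Let a countable Abelian group act ergodically on a standard probability space with measure $\xi$. The $k$-th Host--Kra factor $Z_k(\xi)$ is a $k$-step nilspace with Haar measure, on which the group acts by translations. Its $(k-1)$-step factor is $Z_{k-1}(\xi)$, and the Host--Kra cube measures project to its Haar measures on cubes. A bounded function has zero conditional expectation on $Z_k(\xi)$ if and only if its $U^{k+1}$ seminorm is zero.
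\end{fact}

Translations descend to each level and commute with its structure group. It follows, as in Furstenberg's theorem on skew products, that $Z_k(\xi)$ is uniquely ergodic. Indeed, by induction, averaging an invariant measure over $A_k$ gives the Haar measure. The latter is ergodic, so the two measures coincide.

Let $\lambda$ be a $\Delta_r$-ergodic law of an array $J$. The law $\xi_x$ of each $J_x$ is then $\Gamma$-ergodic.

\begin{lemma}\label{lem:unique}
For $S\subseteq\bits^r$, the support of the image of $\lambda$ in $\prod_{x\in S}Z_k(\xi_x)$ is minimal and uniquely ergodic under $\Delta_r$.
\end{lemma}
\begin{proof}
Each $Z_k(\xi_x)$ is a factor of $Z_k(\lambda)$. The factor maps preserve the cube measures, so they are continuous by Lemma~\ref{lem:rigid}. The support is therefore a topological factor of $Z_k(\lambda)$, which is uniquely ergodic with full support.
\end{proof}

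Given an invariant law on $\Omega^\Gamma$, there is one Borel map $\zeta_k$ that generates $Z_k(\xi)$ for almost every ergodic component $\xi$. For example, let $\zeta_k(J)$ be the conditional law of the other vertices, given the vertex $J$, under the $(k+1)$-cube measure of its component.

\section{Limit Families and Their Shifts}\label{sec:shift}

\subsection{Families}

\begin{definition}
A \emph{family} with values in a compact space $\Omega$ assigns to each type $\tau$ a law $\nu_\tau$ on tables $\Phi\colon\bits^r\to\Omega$, such that $\Phi\sim\nu_{\tau'}$ implies $\Phi^\alpha\sim\nu_\tau$ whenever $\alpha$ carries $\tau'$ to $\tau$. Its \emph{$m$-letter model} is a random table $\Phi\sim\nu_{(1/m,\dots,1/m)}$. The family is \emph{diffuse} if, for every $(\tau,g,\chi)$, the effects of the $m$-letter model satisfy $\E\max_i|D_i(g)|\to0$ as $m\to\infty$. Equivalently, $\E\sum_iD_i(g)^4\to0$.
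\end{definition}

A rational, negation-invariant coupling of several copies of $\bar q$ is again the measure of a type. So statistics of several correlated minors are statistics of a single minor.

\begin{lemma}\label{lem:two}
Fix all weights except those of letters $1$ and $2$, and let $t=q_1/(q_1+q_2)$. Let $\Phi^\pm$ be obtained by merging letter $2$ into letter $1$ with sign $\pm$. For statistics $g,g'$ bounded by $1$,
\[
\E[g(\Phi^+)g'(\Phi^-)]=\sum_{k\ge0}c_k(2t-1)^k,\qquad\sum_k|c_k|\le1,
\]
and all $c_k$ are nonnegative if $g=g'$.
\end{lemma}
\begin{proof}
Divide the weight $q_1+q_2$ among $M$ equal letters. Merge them once with uniformly random signs, and once with the same signs flipped on a random set of size $(1-t)M$. This produces $(\Phi^+,\Phi^-)$. Expand $g$ and $g'$ in the characters of the sign vector. A character of degree $k$ is multiplied by $\E(-1)^Z$, where $Z$ is hypergeometric. If $(1-t)M$ is even, this equals $(2t-1)^{\min(k,M-k)}+o(1)$, uniformly in $k$. This is clear for bounded $\min(k,M-k)$. Otherwise use that $Z$ is a sum of independent Bernoulli variables, so $|\E(-1)^Z|\le e^{-2\mathrm{Var}Z}$. Let $M\to\infty$ along a subsequence of the factorials on which the coefficients converge.
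\end{proof}

Such products span a dense set of statistics. So the expectation of any statistic is continuous in the weights, uniformly as long as the weights being changed are bounded below. In particular, random minors of the $m$-letter model converge in law to $\nu_\tau$.

\begin{lemma}\label{lem:base}
Let $F_N$ be functions on Boolean cubes with values in a fixed finite set, and suppose that $\max_i|D_i(g)|\to0$ for every triple. Along a subsequence, the laws of their random minors converge to a diffuse family.
\end{lemma}
\begin{proof}
Any subsequential limit is a family. By linearity, we may take $\chi$ rational and either odd or even. Let $c(t)$ be the expectation of $\prod_{l=1}^4g(F^{\alpha^l})$ when the coordinates of $(\alpha^1,\dots,\alpha^4)$ are independent with density $1+t\chi^{\otimes4}$. Then
\[
c(t)=\sum_St^{|S|}\Big(\E_\alpha g(F^\alpha)\prod_{i\in S}\chi(\alpha_i)\Big)^4
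\]
has bounded coefficients, and $c'(0)=\sum_iD_i(g)^4$. For rational $|t|<1$, the functions $F_N$ and the $m$-letter models give the same limit of $\E c(t)$. Hence they give the same limit of $\E c'(0)$, which is zero.
\end{proof}

\subsection{Adding Infinitesimal Letters}

Fix a family, a type, and a letter $j$, called the \emph{host}. Split off from the host $d$ new letters, of weights $\lambda_1,\dots,\lambda_d$. For $\omega\in\{0,1\}^d$ consider the table
\[
\Phi_\omega(x)=\Phi\big(x,\ x_j(-1)^{\omega_1},\dots,x_j(-1)^{\omega_d}\big).
\]

\begin{lemma}\label{lem:limit}
The law of $(\Phi_\omega)_\omega$ converges as $\max_i\lambda_i\to0$. The limits for all $d$ form a cubic exchangeable law.
\end{lemma}
\begin{proof}
Fix statistics $g_b$ and reals $t_b$ for $b\in\{0,1\}^d$. Choose $b^0,b^1\in\{0,1\}^d$ uniformly, put $b^\omega=(b_i^{\omega_i})_i$, and let $N(\lambda)=\E\prod_\omega t_{b^\omega}g_{b^\omega}(\Phi_\omega)$. After averaging over $b_i^0$ and $b_i^1$, the two faces in direction $i$ carry the same statistic. By Lemma~\ref{lem:two}, $N$ is non-increasing in each $\lambda_i$ near the origin, so it has a limit there. This holds for all $(t_b)$, so the coefficient of $\prod_bt_b$ has a limit. Since negating a letter preserves the law, that coefficient is $2^{-d}\E\prod_\omega g_\omega(\Phi_\omega)$.

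Restricting along an injective cube morphism amounts to negating small letters, merging them with each other, and merging them into the host. None of these changes the limit.
\end{proof}

By uniform continuity, the limit is unchanged if the weights of the original letters vary by $o(1)$. Let $G^j=(G^j_x(z))_{x\in\bits^r,z\in\Gamma}$ be distributed according to its image under $\Ext$, and define
\[
J_x(z)=G^j_x(x_jz).
\]
For a statistic $g$ and rational $\rho<1$, let $\stab_\rho(g)$ be the expected product of the values of $g$ on two $\rho$-correlated minors. Let $\Pi$ denote the projection onto the $\Delta_r$-invariant functions.

\begin{lemma}\label{lem:shift}
The law of $J$ does not depend on the host, and it is invariant under $\Delta_r$ and $\mathrm{GL}(\Gamma)$. These laws form an $\Omega^\Gamma$-valued family, whose restriction to $z=0$ is the original family. Every statistic $g$ of the original family satisfies
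\begin{equation}\label{eq:stab}
\lim_{\rho\to1}\stab_\rho(g)\ge\|\Pi g\|_2^2.
\end{equation}
\end{lemma}
\begin{proof}
Write $G^1=(G_+,G_-)$, according to whether $x_j=x_1$ or $x_j=-x_1$. Consider finitely many small letters hosted by letter $1$, and one more, called $c$. If we give $c$ the value $x_j$, the others still display the Boolean law with host $1$. If we hand all of them over to letter $j$, they display the Boolean law with host $j$. The two resulting arrays are $(G_+(\omega),G_-(c+\omega))$ and $(G_+(\omega),G_-(c+\mathbf 1-\omega))$. We may use $c+\mathbf 1$ as a basis vector in place of $c$, so Lemma~\ref{lem:twopoint} gives the equalities in law
\[
G^1\sim(G_+(z),G_-(c+z)),\qquad G^j\sim(G_+(z),G_-(c-z)).
\]
By the first, on any finite window we may translate $G_-$ alone by a new basis vector. Every $h$ is a difference $(h+c)-c$ of two such vectors, so all translations of $G_-$ preserve the law. The second then gives $G^j\sim(G_+(z),G_-(-z))$, which says that the law of $J$ is independent of the host. Translations of $G_-$ and of $G^1$ are the shifts with $\theta=e_1-e_j$ and $\theta=2e_1$, and these vectors generate $\mathsf L_r$. Compatibility with signed maps follows from the freedom to choose the host and the symmetry $z\mapsto-z$.

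The $\rho$-correlated type has $r$ large letters, and small letters $(j,a)$ for $a\in\pm[r]\setminus\{j\}$. The letter $(j,a)$ has the value $x_j$ in the first minor and $x_a$ in the second. Regarding all small letters as hosted by letter $1$, we get
\[
\lim_{\rho\to1}\stab_\rho(g)=\langle g,T_yg\rangle,\qquad y=\sum_{j,a}(e_j-e_a)\otimes h_{j,a},
\]
where the $h_{j,a}$ are distinct basis vectors. All elements $\sum_i\theta_i\otimes h_i$ in which $(h_i)$ is a frame and the $\theta_i$ generate $\mathsf L_r$ lie in one $\mathrm{GL}(\Gamma)$-orbit. If $y_1,y_2,\dots$ are copies of $y$ on disjoint sets of basis vectors, their differences lie in this orbit too. Hence $\langle g,T_yg\rangle=\lim_M\|\frac1M\sum_{i\le M}T_{y_i}g\|_2^2\ge\|\Pi g\|_2^2$.
\end{proof}

\subsection{Preserving Diffuseness}

A coordinate might become influential only after we fix a frame. We rule this out by a Cauchy--Schwarz argument, which shows that the same coordinate would be influential for many frames.

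\begin{lemma}\label{lem:diffuse}
If the original family is diffuse, then so is the extended family.
\end{lemma}
\begin{proof}
Let $J$ be the extended $m$-letter model and $\mc I$ its $\Delta_m$-invariant $\sigma$-algebra. Put $\bar D_i(g)=\E[D_i(g)\mid\mc I]$.

\emph{Step 1: effects are almost invariant.} Let $u(\alpha)=g(J^\alpha)-\E[g(J^\alpha)\mid\mc I]$. If $(\alpha,\alpha')$ takes every pair of values, then a subgroup of $\Delta_m$ fixes $J^{\alpha'}$ and acts on $J^\alpha$ as all of $\Delta_r$. Averaging over it gives $\E_J[u(\alpha)u(\alpha')]=0$. So the expected noise stability of $u$ at $1/2$ tends to zero, and
\begin{equation}\label{eq:step1}
\E\sum_i(D_i(g)-\bar D_i(g))^2\to0.
\end{equation}
In particular, shifting a statistic changes its vector of effects by $o(1)$.

\emph{Step 2: averages over frames have small effects.} Let $K$ be a statistic that depends only on $z\in\Z^d$. For a $d$-frame $h$, let $K_h$ be its copy on the span of $h$. Take disjoint tuples $h^j$ and vectors $c^j$ from the standard basis, and put $K_M=\frac1M\sum_{j\le M}K_{h^j}\circ T_{2e_1\otimes c^j}$. We claim that
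\begin{equation}\label{eq:step2}
\lim_{M\to\infty}\limsup_{m\to\infty}\E\max_i|D_i(K_M)|=0.
\end{equation}
Within each component of $G^1$ given by Fact~\ref{fact:exch}, the summands are independent and identically distributed. So $K_M$ converges in $L^2$ to a function $K_\infty$ of the component. By the same law of large numbers, the component is a function of the Boolean part, and is invariant under finite permutations of the basis.

Approximate $K_\infty$ within $\eta$ by a continuous function $K'$ of a finite Boolean cube. Copies of $K'$ on disjoint sets of directions are then $2\eta$-close. By Lemma~\ref{lem:limit}, $K'$ is $3\eta$-close to the same function evaluated on letters of sufficiently small positive weight. This last function is a statistic of the original family, for a finer type, so its effects tend to zero. The $L^2$ estimates pass to the $m$-letter model as $m\to\infty$, and~\eqref{eq:step2} follows.

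\emph{Step 3: a single frame.} By density it suffices to treat $g(J)=\prod_{l=1}^sf_l(J_{x_l}(z_l))$, where $z_l\in\Z^d$ and $|f_l|\le1$. Write $z_l(h)$ for the image of $z_l$ in the span of $h$, and put
\[
\psi(h,\alpha)=\sum_i\bar D_i(g_h)^3\chi(\alpha_i).
\]
Then $|\psi|\le1$, the function $\psi$ is invariant under shifts of $J$, and $\E[g_h(J^\alpha)\psi(h,\alpha)]=\E\sum_i\bar D_i(g)^4$.

Fix $\alpha$. Replace $h$ by $h+k^1+\dots+k^s$, where the $k^l$ are tuples of new basis vectors. Then shift $J$ by $-\sum_l\theta_l\otimes z_l(k^l)$, where $\theta_l=\pm2e_1$ satisfies $\theta_l\cdot(x_l\circ\alpha)=2$. The expectation is unchanged, and the $l$-th factor no longer depends on $k^l$. Average each $k^l$ over many disjoint choices and apply Cauchy--Schwarz $s$ times. In the limit this gives
\[
\Big(\E\sum_i\bar D_i(g)^4\Big)^{2^s}\le\E\prod_{\omega\in\{0,1\}^s}\psi(h^\omega,\alpha),\qquad h^\omega=h+\sum_lk^{l,\omega_l}.
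\]
Any two of the $h^\omega$ together form a frame. Expand the product and average over $\alpha$. A term vanishes unless two of its indices $i$ coincide. So the right side is at most $4^s\E\sum_i\bar D_i(g_h)^2\bar D_i(g_{h'})^2$, where $(h,h')$ is a frame.

We may average $h'$ over $h^1,\dots,h^M$. Note that $D_i(g_{h^j})^2=D_i(K_{h^j})$, where $K=g\otimes g$ is evaluated on two independent minors and the effect is taken with respect to $\chi\otimes\chi$. By~\eqref{eq:step1}, our bound is at most $4^s\E\max_i|D_i(K_M)|+o(1)$. Now apply~\eqref{eq:step2}.
\end{proof}

\begin{lemma}\label{lem:sat}
Every diffuse family is the restriction to $z=0$ of a diffuse, shift-invariant, $\Omega^\Gamma$-valued family in which every statistic satisfies~\eqref{eq:stab}.
\end{lemma}
\begin{proof}
Apply the extension repeatedly, with groups $\Gamma_1,\Gamma_2,\dots$, and identify $\bigoplus_n\Gamma_n$ with $\Gamma$. A shift from an earlier round acts on all the tables $\Phi_\omega$ by one map, and preserves their joint law. So it survives $\Ext$. Diffuseness and~\eqref{eq:stab} hold for statistics that involve finitely many rounds, because enlarging the group can only decrease $\|\Pi g\|_2$. Such statistics are uniformly dense.
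\end{proof}

\section{Ergodic Components Are Functions of Gaussians}\label{sec:gauss}

Fix positive integers $(d_b)_{b\ge1}$ and the law of a random variable $W_0$. A \emph{Gaussian field} on a Euclidean space $H$ is a sequence $W=(W_0,W_1,\dots)$ of independent variables, where $W_b$ is a standard Gaussian vector in $H^{\otimes d_b}$ for $b\ge1$. For a linear map $L\colon H'\to H$, the pullback $L^*W$ keeps $W_0$ and applies $(L^{\mathsf T})^{\otimes d_b}$ to $W_b$. It is a Gaussian field if $L$ is an isometry.

\begin{fact}[Kallenberg~{\cite[Chapter 8]{Kal}}]\label{fact:kal}
Let $(Q_a)$ be countably many continuous linear random functionals on tensor powers of $\ell_2$, whose joint law is invariant under rotations of $\ell_2$. They can be represented by multiple Wiener--It\^o integrals of independent isonormal processes on tensor powers of $\ell_2$, with independent random coefficients. In particular, for suitable $(d_b)$ and $W_0$, their restriction to a finite-dimensional subspace is a Borel function of a Gaussian field on it, and these functions commute almost surely with pullback by isometries.\footnote{The statement for one functional of each order suffices: tensor the $Q_a$ with independent isonormal processes to make the orders distinct, and add those processes to the list.}
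\end{fact}

\begin{lemma}\label{lem:gauss}
For a family as in Lemma~\ref{lem:sat}, there are Borel maps $\Lambda_\tau$ with the following properties. If $W$ is a Gaussian field on $L^2_0(\tau)$, then $\Lambda_\tau(W)$ is almost surely a $\Delta_r$-ergodic law, and $\E\Lambda_\tau(W)=\nu_\tau$. If $\alpha$ carries $\tau'$ to $\tau$, then almost surely the image of $\Lambda_{\tau'}(W)$ under $J\mapsto J^\alpha$ is the value of $\Lambda_\tau$ at the pullback of $W$ by $f\mapsto f\circ\alpha$.
\end{lemma}
\begin{proof}
Work in the $m$-letter model. For each type, and each $g$ in a countable dense set of statistics, expand $\alpha\mapsto g(J^\alpha)$ in an orthonormal product basis. Grouping the coefficients by degree and by the basis functions involved gives countably many random tensors $Q_a$ on $[m]^{d}$. They are bounded in $\ell_2$ and vanish on diagonals. Each homogeneous part of $g(J^\alpha)$ is a finite sum of expressions
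\begin{equation}\label{eq:poly}
Q_a(f_1,\dots,f_d)=\sum_{i_1,\dots,i_d}Q_a(i_1,\dots,i_d)f_1(\alpha_{i_1})\cdots f_d(\alpha_{i_d}),\qquad f_l\in L^2_0(\tau).
\end{equation}
Let $g_S$ be the Efron--Stein components. The noisy influence $\sum_{S\ni i}2^{-|S|}\|g_S\|_2^2$ is a constant multiple of an effect of $i$ on $g\otimes g$, for the $\frac12$-correlated type. So the largest influence of each $Q_a$ tends to zero in probability.

By the multidimensional invariance principle~\cite{Mos}, the joint law of the expressions~\eqref{eq:poly} is asymptotically unchanged if $f(\alpha_i)$ is replaced by $\gamma_i(f)$, where the $\gamma_i$ are independent isonormal processes. These Gaussian versions are defined on tensor powers of $\ell_2$, are uniformly $L^2$-bounded, and are rotation-invariant. Along a subsequence they converge to functionals to which Fact~\ref{fact:kal} applies. Pass to a further subsequence along which, for every type, $J^\alpha$ and the expressions~\eqref{eq:poly} converge jointly.

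Let $I$ be a bounded $\Delta_r$-invariant function, and let $g$ be $\eta$-close to it in $L^2(\nu_\tau)$. By~\eqref{eq:stab}, $\stab_\rho(g)\ge\|g\|_2^2-2\eta^2$ for some $\rho<1$. So, for all large $m$, $g(J^\alpha)$ is $O(\eta)$-close to its part of some bounded degree. Hence in the limit $I$ is a function of the restriction of $(Q_a)$ to $L^2_0(\tau)$. The same then holds for the ergodic component, and this defines $\Lambda_\tau$.

If $\alpha$ carries $\tau'$ to $\tau$, it maps $\mathsf L_{r'}$ onto $\mathsf L_r$, so it sends ergodic components to ergodic components. It also sends the joint limit for $\tau'$ to the joint limit for $\tau$. This gives the last claim.
\end{proof}

\section{A Euclidean Ramsey Lemma}\label{sec:ramsey}

\begin{fact}[Partite lemma~{\cite[Lemma 12]{HKST}}]\label{fact:partite}
Let $Y$ be a finite alphabet, $n\ge|Y|$ and $c\ge1$. There is a multiple $N$ of $n$ such that every $c$-coloring of $Y^N$ admits a map $\pi\colon[N]\to[n]$, with fibers of equal size, for which the following holds. If the first $|Y|$ entries of $y\in Y^n$ list $Y$, then permuting the other entries does not change the color of $y\circ\pi$.
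\end{fact}

This statement, like Ramsey's theorem, can be applied to several blocks of coordinates at once by the usual product argument. One takes rapidly increasing block lengths and treats the longest block first, coloring each of its words by the list of colors obtained in all contexts.

Let $\beta$ be a type whose letters are divided into \emph{classes}, with equal weights inside each class. Give $\R^\beta$ the weighted inner product, and let $P$ be the projection onto the space $V_0$ of vectors that are constant on classes. A \emph{slice} is a nonempty set of the form $\{x\in\bits^\beta:Px=p\}$. An \emph{odd functional} is a map $x\mapsto\theta\cdot x$ where $\theta$ is an integer vector with odd sum.

\begin{lemma}\label{lem:euclid}
Let $\mc S_1,\dots,\mc S_s$ be slices. Suppose that for each $l$ some odd functional $\psi_l=\psi_l\circ P$ equals $1$ on $\mc S_l$. For every $c$ there are a rational inner product on a space $H_1=\R^N\oplus V_0$ and a finite set $\mc J$ of rational isometries $\iota\colon\R^\beta\to H_1$, each with second component $P$, such that:
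\begin{enumerate}
\item For every $c$-coloring of $H_1$ there is $\iota\in\mc J$ for which each set $\iota(\mc S_l)$ is monochromatic.
\item For each $\iota\in\mc J$ and each letter $e$ there is a linear functional $\psi$ on $H_1$ such that $\psi(\iota x)=x_e$, and $\psi\circ\iota'$ is an odd functional for all $\iota'\in\mc J$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a list of odd functionals for each class, starting from the list of its coordinates. Evaluating the lists at $x$ gives a word $A(x)$. We make one step for each pair consisting of a slice $\mc S_l$ and a class. Let $Y$ be the set of values that the current list of this class takes on $\mc S_l$. These are odd integers. Replace the list by the functionals $y\psi_l$ for $y\in Y$, followed by $T$ copies of the old list. Then repeat every entry equally often, to reach the length given by Fact~\ref{fact:partite} for a sufficiently large number of colors. We consider all the maps $A$ obtained by rearranging the final lists.

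In the list of a class, each coordinate $x_e$ occurs the same number of times. Give every position of this list the weight of $e$ divided by that number. Define
\[
\iota(x)=(A(x)-\overline{Px},\ Px),
\]
where $\overline{Px}$ has at each position the mean of $x$ on the corresponding class. The positions holding coordinates contribute $\|x-Px\|^2$ to the squared norm. The other positions contribute a quadratic form $Q(Px)$, which is the same for all rearrangements. The positions introduced in one step have total weight at most $|Y|/T$, and $T$ is chosen after $Y$. So we can ensure that $Q(p)<\|p\|^2$ for all nonzero $p\in V_0$. Equipping $V_0$ with the form $\|p\|^2-Q(p)$ makes every $\iota$ an isometry. Each entry of $A(x)$ is a fixed linear functional of $\iota(x)$, which gives item 2.

A coloring of $H_1$ gives a coloring of words for each slice, since $Px$ is constant there. Go through the steps in reverse. At the step for $\mc S_l$ and a given class, apply Fact~\ref{fact:partite} to the coloring for $\mc S_l$, simultaneously for the finitely many possible contents of the other lists. This chooses an arrangement, along which we pull back all the colorings to the previous lists. On $\mc S_l$ the functionals $y\psi_l$ list $Y$, so the coloring for $\mc S_l$ becomes invariant under permutations of this list. Later pullbacks preserve the invariance. At the end, each coloring is invariant under permutations within every class, so it is constant on its slice.
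\end{proof}

\section{Proof of Theorem~\ref{thm:inv}: the Invariance Principle}\label{sec:induction}

Fix a family as in Lemma~\ref{lem:sat}, and the maps $\Lambda_\tau$ of Lemma~\ref{lem:gauss}.

\subsection{Systems}

\begin{definition}
A \emph{system} has finitely many variables and constraints. A constraint $C$ has a type $\tau_C$ with $r_C$ letters, and a point $x^{C,v}\in\bits^{r_C}$ for each of its variables $v$. An \emph{integer solution} is a choice of vectors $\theta_C\in\Z^{r_C}$ with odd sums such that $n_v=\theta_C\cdot x^{C,v}$ is independent of $C$. We require:
\begin{enumerate}
\item There are isometries $\iota_C$ from the spaces $L^2_0(\tau_C)$ into a Euclidean space $H$, spanned by their images, such that $w_v=\iota_C(x^{C,v})$ is independent of $C$. Images of rational functions have rational inner products.
\item For each $C$ and $j\in[r_C]$, some integer solution has $n_v=x^{C,v}_j$ for all $v\in C$.
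\end{enumerate}
\end{definition}

Given a Gaussian field $W$ on $H$, put $\lambda_C=\Lambda_{\tau_C}(\iota_C^*W)$. A point of $\bits^r$ is a signed map to the one-letter type. So by Lemma~\ref{lem:gauss}, the marginal $\xi_v$ of $\lambda_C$ at $x^{C,v}$ is determined by $W$ and $w_v$. Let $Y_C^k\subseteq\prod_{v\in C}Z_k(\xi_v)$ be the support of the image of $\lambda_C$.

\begin{theorem}\label{thm:tower}
For every $k\ge0$, every system and almost every $W$, there is a coupling of arrays $J^C\sim\lambda_C$ in which $\zeta_k(J^C_{x^{C,v}})$ is independent of $C$, for each $v$.
\end{theorem}

\begin{lemma}\label{lem:point}
Such a coupling exists if there are points $z_v\in Z_k(\xi_v)$ with $(z_v)_{v\in C}\in Y_C^k$ for all $C$.
\end{lemma}
\begin{proof}
The set of such tuples is compact. For integer solutions $n,n'$ and $h\in\Gamma$, translating each $z_v$ by $\frac{n_v-n'_v}{2}h$ preserves this set. These maps generate an Abelian group, so they preserve a probability measure on it. By requirement 2, they induce on $Y_C^k$ the whole action of $\Delta_{r_C}$. By Lemma~\ref{lem:unique}, the marginal on $C$ is the image of $\lambda_C$. Sample each $J^C$ from $\lambda_C$ conditionally on its image.
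\end{proof}

The case $k=0$ is trivial. For the next three subsections, assume that Theorem~\ref{thm:tower} holds for $k-1$ and all systems, and fix a system.

\subsection{Making a Large Minor Constant on Slices}

Choose short rational vectors $g_1,\dots,g_p$ that span $H$ and sum to zero, and vectors $\gamma_i$ with $\sum_i\langle g_i,w\rangle\gamma_i=w$ for all $w\in H$. Define probability measures $\mu_{C,i}$ on $\pm[r_C]$ by
\[
\E_{\mu_{C,i}}f=\langle g_i,\iota_Cf\rangle\qquad\text{for } f\in L^2_0(\tau_C).
\]
They are rational, they are positive because the $g_i$ are short, and their average is the measure of $\tau_C$. For each variable $u$, fix an integer solution $(\theta^u_C)_C$, with values $(n^u_v)_v$, such that $n^u_u=1$. Let $R$ be an odd number larger than all $\|\theta^u_C\|_1$.

A \emph{design} is a type $\beta$ of the following form. It has $p$ \emph{blocks} of equal weight, and we divide the weight of a block into $K$ \emph{units}. For each variable $u$, block $1$ contains a \emph{small class} $S_u$ of $2M_u+R$ letters, each weighing one unit. The remaining weight of block $i$ is shared equally by a \emph{large class} of $N_i$ letters. Let
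\[
\mc S_v=\Big\{x\in\bits^\beta:\ \text{the weighted mean of $x$ on block $i$ is $\langle g_i,w_v\rangle$, and }\sum_{e\in S_u}x_e=n^u_v,\text{ for all }i,u\Big\}.
\]
We only consider designs for which these sets are nonempty. Each $\mc S_v$ is then a slice, and the sum over $S_v$ is an odd functional that equals $1$ on it. If two of these slices coincide, then so do the vectors $w_v$ and the laws $\xi_v$.

A signed map $\alpha\colon\beta\to\pm[r_C]$ is \emph{admissible} for $C$ if it sends the normalized weights of each block $i$ to $\mu_{C,i}$, and $\sum_{e\in S_u}e_{\alpha(e)}=\theta_C^u$ for each $u$. It then carries $\beta$ to $\tau_C$, and $x^{C,v}\circ\alpha\in\mc S_v$ for all $v\in C$.

\begin{lemma}\label{lem:freeze}
For almost every $W$, every design and every $\eta>0$, there are maps $z\colon\mc S_v\to Z_k(\xi_v)$ such that:
\begin{enumerate}
\item $(z(x^{C,v}\circ\alpha))_{v\in C}\in Y^k_C$ whenever $\alpha$ is admissible for $C$.
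\item The image of $z(\mc S_v)$ in $Z_{k-1}(\xi_v)$ has diameter at most $\eta$, for each $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a design and a number $c$ of colors; there are countably many choices. Take $H_1$ and $\mc J$ from Lemma~\ref{lem:euclid}. Write $L^2_0(\beta)=\R^\beta\oplus E$, where $E$ consists of the even functions, and extend each $\iota\in\mc J$ by the identity on $E$. We form an auxiliary system in $H'=H_1\oplus E$. Its variables are the vectors $\iota(x)$, for $\iota\in\mc J$ and $x\in\bigcup_v\mc S_v$. It has one constraint of type $\beta$ for each $\iota$, in which the variable $\iota(x)$ is at the point $x$. Item 2 of Lemma~\ref{lem:euclid} supplies the required integer solutions.

Let $L_0f=\sum_i(\text{mean of $f$ on the letters of block $i$})\,\gamma_i$. On $\R^\beta$ this map factors through $P$. So there is one linear map $L\colon H'\to H$ with $L\circ\iota=L_0$ for all $\iota$. By construction,
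\begin{equation}\label{eq:L}
L\iota(f\circ\alpha)=\iota_Cf\quad\text{for admissible $\alpha$},\qquad L\iota(x)=w_v\quad\text{for }x\in\mc S_v.
\end{equation}
Extend $W$ to a Gaussian field on $H\oplus H'$, and define $W^{(N)}$ on $H'$ as follows. For $b\le N$, pull back the $b$-th component by $y\mapsto(\sqrt{1-1/N}\,Ly,\ y/\sqrt N)$. For $b>N$, pull it back by $y\mapsto(0,y)$. The first map is injective, so the law of $W^{(N)}$ is absolutely continuous with respect to that of a Gaussian field on $H'$. The induction hypothesis therefore gives a coupling of arrays $J^\iota\sim\Lambda_\beta(\iota^*W^{(N)})$ in which $\zeta_{k-1}(J^\iota_x)$ depends only on $\iota(x)$. By measurable selection, we choose it measurably in $W^{(N)}$.

On a subspace where $L$ is an isometry, $W^{(N)}$ is exactly a Gaussian field, and it converges componentwise to $L^*W$. When random variables with a fixed law converge in probability, so does every Borel function of them, by Lusin's theorem. By~\eqref{eq:L} and Lemma~\ref{lem:gauss}, the conditional law of $(J^\iota)^\alpha$ thus tends to $\lambda_C$ in probability, for admissible $\alpha$. Likewise, that of $J^\iota_x$ tends to $\xi_v$ for $x\in\mc S_v$.

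Take a weak limit of the joint laws of $W$ and $(J^\iota)_\iota$. In the limit, given $W$, the arrays $(J^\iota)^\alpha$ and $J^\iota_x$ have laws $\lambda_C$ and $\xi_v$. The unconditional law of each such $J^\iota_x$ did not depend on $N$. So the equalities between values of $\zeta_{k-1}$ persist, again by Lusin's theorem.

Now fix a typical $W$. Choose $c$ so that each $Z_{k-1}(\xi_v)$ has a partition into $c$ sets of diameter at most $\eta$. Sample the arrays, and color $\iota(x)$ by the part containing the image of $J^\iota_x$. Take $\iota$ from item 1 of Lemma~\ref{lem:euclid}, and let $z(x)$ be the image of $J^\iota_x$ in $Z_k(\xi_v)$.
\end{proof}

\subsection{Extracting Two Points per Variable}

\begin{lemma}\label{lem:pairs}
For almost every $W$ there are $z_v^+,z_v^-\in Z_k(\xi_v)$, with the same image in $Z_{k-1}(\xi_v)$, such that $\big(z_v^{x^{C,v}(a)}\big)_{v\in C}\in Y_C^k$ for every $C$ and every signed letter $a\in\pm[r_C]$.
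\end{lemma}
\begin{proof}
Fix $\eta>0$, and partition each $Z_k(\xi_v)$ into finitely many cells of diameter at most $\eta$. Choose a design by taking first the $M_u$, then $K$, and then the $N_i$ sufficiently large and divisible. Take $z$ from Lemma~\ref{lem:freeze}. Color $x\in\mc S_v$ by the cell of $z(x)$, and give all other points a dummy color.

Apply the product form of Fact~\ref{fact:partite}, with $Y=\bits$, to split each large class into parts weighing one unit. Consider the points $x\in\mc S_v$ that are constant on parts, and take the values $(t,-t)$ on the first two parts of every large class. The sum of $x$ on each class is fixed on $\mc S_v$. So the color of $x$ depends only on $v$, on $t$, and on the values of $x$ on the small classes.

Call $M_u+R$ letters of $S_u$ positive and the other $M_u$ negative, and give them the \emph{default values} $t$ and $-t$, respectively. Color a tuple of sets of at most $R$ positive letters, one set in each $S_u$, by the colors obtained for all $(v,t)$ when exactly these letters deviate from their defaults. The product form of Ramsey's theorem gives sets $S'_u$ of $R$ positive letters, for whose subsets this color depends only on the sizes. The default values on $S_u\setminus S'_u$ sum to zero. So if $x\in\mc S_v$ deviates only inside the sets $S'_u$, these sizes are determined by $v$ and $t$. All such $x$ therefore have one color $c_v(t)$.

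Given $C$ and $a$, define $\alpha$ as follows. Send the first two parts of each large class to $a$ and $-a$. Send the positive and negative letters of $S_u\setminus S'_u$ to $a$ and $-a$. Map $S'_u$ so that $\sum_{e\in S'_u}e_{\alpha(e)}=\theta^u_C$, which is possible by the choice of $R$. Since $K$ is large and divisible, we can map the remaining parts so that each block $i$ goes to $\mu_{C,i}$. Then $\alpha$ is admissible. So $Y^k_C$ has a point whose $v$-th coordinate lies in $z(\mc S_v)$ and in the cell $c_v(x^{C,v}(a))$, for every $v\in C$.

Choose $z_v^t$ in $z(\mc S_v)\cap c_v(t)$. These points satisfy the lemma up to an error $\eta$. Let $\eta\to0$ and use compactness.
\end{proof}

\subsection{Main Induction: Proving Theorem~\ref{thm:tower}}

Take the points of Lemma~\ref{lem:pairs}, and write $z_v^+=z_v^-+a_v$, with $a_v$ in the top structure group of $Z_k(\xi_v)$. Fix $C$. For $\theta\in\Z^{r_C}$ with odd sum, put
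\[
y(\theta)=\Big(z_v^-+\tfrac{1+\theta\cdot x^{C,v}}{2}\,a_v\Big)_{v\in C}.
\]
We know that $y(e_a)\in Y_C^k$ for every signed letter $a$. The translation by structure groups that takes $y(e_a)$ to $y(e_b)$ commutes with $\Delta_{r_C}$. It maps the minimal set $Y_C^k$ to a minimal set that meets $Y_C^k$, and hence onto $Y_C^k$. Since the vectors $e_b-e_a$ generate $\mathsf L_{r_C}$, every $y(\theta)$ lies in $Y_C^k$.

Thus, for any integer solution, the points $z_v=z_v^-+\frac{1+n_v}{2}a_v$ satisfy all the constraints. Lemma~\ref{lem:point} completes the induction.\qed

\subsection{From Host--Kra Factors to Assignments}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
If the theorem fails, then its conclusion fails for a sequence $F_N$ whose effects tend to zero for every triple. Apply Lemmas~\ref{lem:base} and~\ref{lem:sat} to the $B^2$-valued functions $x\mapsto(F_N(x),F_N(-x))$.

We turn the certificate into a system. Write the support of $\mu_C$ as $\{\pm t_1,\dots,\pm t_r\}$. Let $\tau_C$ have weights $2\mu_C(t_j)$, and put $x^{C,v}=(t_j(v))_j$. The queries of the test on $C$ are then the points $x^{C,v}\circ\alpha$ for a random $\alpha$. Let $(w_v)$ be vectors with Gram matrix $K$. The map $x^{C,v}\mapsto w_v$ preserves inner products, and we extend it to $L^2_0(\tau_C)$ using a new orthogonal summand. Item 2 of Definition~\ref{def:cert} gives the integer solutions.

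If $x^{C,u}=\pm x^{C,v}$ in some constraint, then the same relation holds between $w_u$ and $w_v$, and in every integer solution. Identify such variables up to sign, transitively. The signs are consistent, since integer solutions have odd entries. By item 2, identified variables obey their relation in every constraint that contains both. A $B^2$-value for a representative provides $B$-values for all variables identified with it. So we may assume that $x^{C,u}\ne\pm x^{C,v}$ for distinct $u,v\in C$.

For such $u,v$, choose letters $j,j'$ at which the product $x^{C,u}x^{C,v}$ has opposite signs. Then $\theta=x^{C,v}_je_j+x^{C,v}_{j'}e_{j'}$ satisfies $\theta\cdot x^{C,u}=0$ and $\theta\cdot x^{C,v}=2$. The subgroup $\theta\otimes\Gamma$ thus acts trivially on the array of $u$, and acts as $\Gamma$ on that of $v$. The standard box-seminorm inequality~\cite{Host}, which is one application of Cauchy--Schwarz for each $u\ne v$, gives
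\[
\Big|\E_{J\sim\lambda_C}\prod_{u\in C}f_u(J_{x^{C,u}})\Big|\le\|f_v\|_{U^{k+1}(\xi_v)}
\]
for $1$-bounded $f_u$, where $k$ is the largest arity. By Fact~\ref{fact:hk}, we may replace every $f_u$ on the left by its conditional expectation on $Z_k(\xi_u)$.

Now sample $W$, and then points $z_v\in Z_k(\xi_v)$ from the coupling of Theorem~\ref{thm:tower}. Independently for each $v$, sample $J_v\sim\xi_v$ conditionally on $z_v$, and output $J_v(0)$. Given $W$, the arrays $(J_v)_{v\in C}$ have the corresponding marginal of $\lambda_C$ as their law. Since $\E\lambda_C=\nu_{\tau_C}$, the output on $C$ has exactly the limiting law of the answers of $F_N$. This is a contradiction for large $N$.
\end{proof}

\section{The Algorithm and the Hardness Reduction}

\subsection{Finding a Certificate}

Certificates are exact objects, whereas SDPs can only be solved approximately. We bridge this by simultaneous Diophantine approximation, in the manner of~\cite{GLS}.

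\begin{lemma}\label{lem:alg}
There is a polynomial-time algorithm that finds a certificate or correctly reports that the instance is unsatisfiable.
\end{lemma}
\begin{proof}
We maintain negation-closed sets $A_C$ of assignments satisfying $R_C$, and a rational subspace $L\subseteq\R^V$. Every satisfying assignment will lie in $L$ and restrict into every $A_C$. Initially these are as large as possible.

By solving linear equations over $\Z$, repeatedly remove the pairs $\pm t$ that violate item 2 of Definition~\ref{def:cert} for the current sets. Let $\mc A$ be the affine space of block-diagonal matrices $X=K\oplus\mathrm{diag}(\mu_C(t))$ such that $K$ is symmetric with range in $L$, each $\mu_C$ is an even signed measure of mass $1$ on $A_C$, and the equations in item 1 hold. A satisfying assignment $x$ gives a positive semidefinite $X(x)\in\mc A$, with $K=xx^{\mathsf T}$. Reject if $\mc A$ is empty.

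Regard the first block as an operator on $L$, and maximize the least eigenvalue over $\mc A$. The dual program minimizes $\langle Y,X\rangle$ over the positive semidefinite $Y$ of trace $1$ for which this quantity is constant on $\mc A$. The trace is constant on $\mc A$, so a multiple of the identity is strictly feasible for the dual. The ellipsoid method gives exactly feasible, nearly optimal rational points for both programs. So for any polynomial $p$ we can find either a positive definite $X\in\mc A$, which is a certificate, or a dual point of value at most $2^{-p}$.

In the second case, some diagonal entry of $Y$ is at least $1/D$, where $D=|V|+\sum_C|A_C|$. If it belongs to $(C,t)$, then no satisfying assignment restricts to $\pm t$, and we remove this pair. Otherwise, let $y\in L$ be the corresponding column of the first block, scaled so that $\|y\|_\infty=1$. Every satisfying assignment has $|y\cdot x|\le D2^{-p/2}$. Lattice basis reduction finds an integer $1\le Q\le2^{O(|V|^2)}$ and $z\in\Z^V$ with $\|Qy-z\|_\infty\le1/(2|V|)$. For large $p$ we get $|z\cdot x|<1$, so $z\cdot x=0$, whereas $z\cdot y>0$. Replace $L$ by the smaller space $L\cap z^\perp$.

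Now start again. There are at most $D$ rounds, and the vectors defining $L$ have polynomial size.
\end{proof}

\subsection{Effects under Random Pairings}

\begin{lemma}\label{lem:pairing}
Fix $\tau$, $\chi$ and $\delta>0$. Every $G\colon(\pm[r])^{2n}\to[-1,1]$ has a set $\mc L\subseteq[2n]$ of size $O_{\tau,\delta}(1)$ with the following property. For a uniformly random $2$-to-$1$ map $\pi\colon[2n]\to[n]$, put $D_j=\E_{\alpha\sim\bar q^{\,n}}[G(\alpha\circ\pi)\chi(\alpha_j)]$. With probability $1-o(1)$, uniformly in $G$, every $j$ with $|D_j|\ge\delta$ lies in $\pi(\mc L)$.
\end{lemma}
\begin{proof}
We first show that $\E_\alpha G(\alpha\circ\pi)$ has variance $o(1)$ over $\pi$. Subtract from $G$ its symmetrization under $S_{2n}$, whose mean does not depend on $\pi$. The variance is then $\E[G(\alpha\circ\pi)G(\alpha'\circ\pi)]$, for independent $\alpha,\alpha'$. Suppose the two words have joint counts $2k_{ab}$, and marginal counts $2k_a$ and $2k'_b$. The density of their joint law with respect to the product of their laws is
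\[
\frac{(2n-1)!!\,\prod_{a,b}(2k_{ab}-1)!!}{\prod_a(2k_a-1)!!\,\prod_b(2k'_b-1)!!}=\Theta_\tau(e^{nI}),
\]
where $I$ is the mutual information of $(k_{ab}/n)$. Since $\E[nI]=O_\tau(1)$, the part with $nI>T$ contributes $O_\tau(1/T)$. The rest is an operator that commutes with $S_{2n}$ and has Hilbert--Schmidt norm $O_{\tau,T}(1)$. For large $n$, every nontrivial irreducible representation that occurs has dimension at least $2n-1$. So this part contributes $O_{\tau,T}(n^{-1/2})$, which proves the claim.

Let $E\subseteq[n]$ have size $\lfloor n/3\rfloor$, and let $\pi_E$ record the pairs mapped into $E$. Apply the claim to the other coordinates, for each fixed $\pi_E$ and $\alpha|_E$. By Bessel's inequality and symmetry,
\[
\E\big(D_j-\E[D_j\mid\pi_E]\big)^2=o(1/n)\qquad\text{for }j\in E.
\]
Take two such sets with $E\cap E'=\{j\}$. Given $\pi^{-1}(j)$, the variables $\pi_E$ and $\pi_{E'}$ interact only through two disjoint random sets of density at most $1/3$. By the spectrum of the Kneser graph, their maximal correlation is at most $1/2$. As $D_j$ is close to a function of each, we get $\E(D_j-d(\pi^{-1}(j)))^2=o(1/n)$, where $d(\{a,b\})=\E[D_j\mid\pi^{-1}(j)=\{a,b\}]$. So with probability $1-o(1)$, all these differences are less than $\delta/2$.

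Write $w=\alpha\circ\pi$. By Bayes' rule,
\[
d(\{a,b\})=\E\big[G(w)\,\chi(w_a)1_{w_a=w_b}/\bar q(w_a)\big]+o(1).
\]
For any fixed number of disjoint pairs, the factors multiplying $G$ are asymptotically independent and centered. By Bessel's inequality, every matching of pairs with $|d|\ge\delta/2$ has size $O_\tau(\delta^{-2})$. Let $\mc L$ be the vertex set of a maximal such matching.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:pcsp}}

The algorithm accepts when Lemma~\ref{lem:alg} finds a certificate. Let $\Upsilon$ be an accepted instance of value $s$, and let $\eps>0$. We show that, under Conjecture~\ref{conj}, it is NP-hard to distinguish satisfiable instances from those of value at most $s+3\eps$.

Given a rich game, create variables $(u,x)$ for each left vertex $u$ and $x\in\bits^{2n}$, and $(v,y)$ for each right vertex $v$ and $y\in\bits^n$. For every edge, identify $(v,y)$ with $(u,y\circ\pi_{uv})$. To sample a constraint, choose the right endpoint $v$ of a random edge, a random constraint $C$ of $\Upsilon$, and strings $(y_i)_{i\in C}\sim\mu_C^{\otimes n}$. Apply $(R_C,\phi_C)$ to the variables $(v,y_i)$. If the game has value $1$, the dictatorships of a perfect labeling respect the identifications and satisfy every $R_C$.

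Conversely, an assignment of value at least $s+3\eps$ gives functions with $F_v(y)=F_u(y\circ\pi_{uv})$ on every edge. For at least an $\eps$ fraction of the edges, $F_v$ has value at least $s+2\eps$ in the test. No distribution on $B^V$ has value above $s$. So by Theorem~\ref{thm:inv}, such an $F_v$ has a coordinate $\ell(v)$ with an effect larger than $\delta$ in absolute value, for one of finitely many triples.

For each $u$, apply Lemma~\ref{lem:pairing} to $G(\alpha)=g(F_u^\alpha)$ for each of these triples, after rescaling $g$. Let $\mc L_u$ be the union of the resulting sets. Its size is bounded in terms of $\Upsilon$ and $\eps$. By richness, if $n$ is large then $\ell(v)\in\pi_{uv}(\mc L_u)$ for at least an $\eps/2$ fraction of the edges. Labeling each $u$ by a random element of $\mc L_u$ shows that the game has value $\Omega_{\Upsilon,\eps}(1)$. It remains to choose the soundness in Conjecture~\ref{conj} below this value. A small soundness also forces $n$ to be large, because a random labeling has value $1/n$.

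Letting $s$ approach $s_*$ proves Theorem~\ref{thm:main}. For Theorem~\ref{thm:pcsp}, let the functions $\phi$ be the indicators of the relations of $\mathbb B$. If every accepted instance has value $1$, the algorithm solves $\mathrm{PCSP}(\mathbb A,\mathbb B)$. Otherwise some accepted instance has $s<1$, and the reduction above, with $s+3\eps<1$, shows that the problem is NP-hard.\qed

\end{document}
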